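\documentclass[11pt, oneside]{amsart}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{repeated}{\repeatedname}
\newenvironment{reptheorem}[1]{\def\repeatedname{Theorem~\ref{#1}}\begin{repeated}}{\end{repeated}}
\newenvironment{repcorollary}[1]{\def\repeatedname{Corollary~\ref{#1}}\begin{repeated}}{\end{repeated}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kk}{\mathcal K}
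\newcommand{\Ll}{\mathcal L}
\newcommand{\Nn}{\mathcal N}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Kh}[1]{[\![#1]\!]}

\begin{document}

\title[Nonlinear cyclic actions on $S^4$ and $\CP^2$]{Nonlinear Cyclic Actions of Odd Order on the Four-Sphere and the Complex Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be a positive integer with an odd divisor greater than three, such as a prime $n\geq5$.
We show that the standard $S^4$, $B^4$, and $\CP^2$ admit smooth $\Z_n$--actions that are topologically linear but not smoothly linear.
The actions on $S^4$ and $B^4$ have isolated fixed points.
The action on $\CP^2$ is homologically trivial, which disproves a linearization conjecture stated by Meier and Scott.

The actions come from Pao's circle actions on $S^4$, and they are detected by the Jones polynomial of a knot in the orbit space.
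The proof uses no gauge theory.
Its main ingredient is an invariant of tori in $L(p,1)\times I$, defined as a twisted trace on Khovanov complexes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Every smooth action of a finite group on $S^3$ is linear.
In dimension four this fails for a topological reason: Giffen and Gordon found periodic diffeomorphisms of $S^4$ whose fixed spheres have nonabelian knot groups~\cite{Gif66,Gor74}.
The harder problem is whether an action can be nonlinear when nothing in its topology forces it to be; see the surveys~\cite{Che10,Edm18}.
Meier and Scott put this problem forward as a central motivation for their theory of equivariant trisections~\cite{MS25}.
They record as open the question of whether $\Z_p$ can act nonlinearly on $B^4$ with an isolated fixed point, and they conjecture that every homologically trivial cyclic action on $\CP^2$ is linear~\cite[Conjecture~8.2]{MS25}.
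Our main result answers the question for every prime $p\geq5$ and disproves the conjecture.

\begin{reptheorem}{thm:main}
Let $n$ be a positive integer with an odd divisor greater than three.
There are smooth, orientation-preserving, semi-free $\Z_n$--actions
\begin{enumerate}
\item on the standard $S^4$, with two fixed points;
\item on the standard $B^4$, with one fixed point; and
\item on the standard $\CP^2$, homologically trivial and fixing a point and a projective line,
\end{enumerate}
each of which is topologically equivalent to a linear action, but is not smoothly equivalent to any linear action.
\end{reptheorem}

By the low-genus classification in~\cite[Section~7]{MS25}, the actions (1) and (3) have no equivariant trisection of genus less than two.
So the trisection form of the conjecture~\cite[Conjecture~8.3]{MS25} is false as well.

The actions themselves are classical.
For each knot $K\subset S^3$ and each pair of coprime weights $(a,b)$, Fintushel and Pao constructed a circle action on $S^4$ in whose orbit space the non-free orbits trace out $K$~\cite{Fin76,Pao78}.
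A finite subgroup of order prime to $ab$ acts freely away from two points, and its singular set retains no trace of $K$.
Meier and Scott suggest studying the cyclic subgroups of these circle actions~\cite[Subsection~8.2]{MS25}.
We show that their smooth equivalence class can still depend on the knot.

\begin{reptheorem}{thm:jones}
Let $K$ be a two-bridge knot whose Jones polynomial has a root of multiplicative order $p\geq5$ in $\overline\F_2$.
Let $n$ be a multiple of $p$, and let $a$ and $b$ be coprime integers with $a\equiv b\pmod n$ and $2a\equiv1\pmod p$.
Then, the quotient $W_K$ of the exterior of the fixed points of Pao's action by $\Z_n$ is not diffeomorphic to $L(n,1)\times I$.
\end{reptheorem}

For example, the figure-eight knot gives a nonlinear $\Z_5$--action, and the trefoil gives a nonlinear $\Z_7$--action.
The manifold $W_K$ is homeomorphic to $L(n,1)\times I$, and its universal cover is the standard $S^3\times I$.
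It is therefore also a counterexample to Chen's conjecture that a smooth $s$--cobordism of elliptic $3$--manifolds is a product whenever its universal cover is~\cite{Che06}.
For odd orders, we obtain closed and open examples too.

\begin{repcorollary}{cor:closed}
Let $p\geq5$ be odd.
\begin{enumerate}
\item There is a smooth $4$--manifold that is homeomorphic but not diffeomorphic to $S^1\times L(p,1)$ and is $p$--fold covered by the standard $S^1\times S^3$.
\item There is a smooth, semi-free $\Z_p$--action on the standard $\R^4$ with one fixed point that is topologically linear but not linear.
\end{enumerate}
\end{repcorollary}

The closest earlier examples are of a different kind.
The exotic free involution of Fintushel and Stern reverses the orientation of $S^4$~\cite{FS81}.
Miyazawa's exotic involutions of $\CP^2$ act nontrivially on homology~\cite{Miy23,HKM24}.
The nonlinear actions on $\CP^2$ of Hambleton, Lee, and Madsen are by noncyclic groups and have knotted singular sets~\cite{HLM89}.
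The exotic cyclic actions of Fintushel, Stern, and Sunukjian live on manifolds with more homology~\cite{FSS09}.
Exotic $4$--spheres have recently been announced by OpenAI and by Alp\"oge and Claude; see~\cite{Wan26} for an account.
Assuming the first announcement, Akhmedov and Park obtain exotic copies of $S^1\times L(p,q)$ by connected sum, and these are detected by their exotic finite covers~\cite{AP26}.
Our examples have standard covers, and nothing below depends on those announcements.

The proof has two parts.
In Section~\ref{sec:invariant}, we define an isotopy invariant $\Phi$ of framed links of tori in $L(p,1)\times I$, with values in $\overline\F_2$ and with $\Phi(\varnothing)=1$.
On tori that are invariant under any locally defined free circle action, $\Phi$ satisfies the Kauffman bracket skein relations.
If $W_K$ were a product, then $\Phi$ would give a linear functional on the skein module of the exterior of $K\#K$.
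In Section~\ref{sec:skein}, we show that any functional with the same formal properties must vanish on the empty link.

Several ideas are borrowed.
The twisted trace is modeled on the quantum trace of Beliakova, Putyra, and Wehrli, who showed that a spun link in $S^1\times\R^3$ evaluates to its Jones polynomial~\cite{BPW19}.
Skein modules of surfaces in $3$--manifolds were introduced by Asaeda and Frohman~\cite{AF07}.
Our treatment of isotopies across a handle follows the work of Manolescu and Neithalath~\cite{MN22} on the skein lasagna modules of Morrison, Walker, and Wedrich~\cite{MWW22}, which Ren and Willis first used to detect exotic $4$--manifolds~\cite{RW24}.
The new points are that the quantum trace extends from the solid torus to the lens space $L(p,1)$, and that its existence obstructs a product structure.

Section~\ref{sec:background} contains background, Section~\ref{sec:actions} describes the actions, and Section~\ref{sec:proofs} proves the results stated above.
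We do not treat the primes $2$ and $3$, and we do not settle the Unknot Linearization Conjecture~\cite[Conjecture~8.1]{MS25}; see Section~\ref{sec:open}.

\section{Background}\label{sec:background}

In this section, we fix conventions and state the results on link homology and skein theory that we use.
Manifolds and actions are smooth.
An action on $S^4$, $B^4$, or $\R^4$ is \emph{linear} if it is conjugate by a diffeomorphism to an orthogonal action, and an action on $\CP^2$ is \emph{linear} if it is so conjugate to a subgroup of $PU(3)$.
It is \emph{topologically linear} if there is a conjugating homeomorphism.

We write $I=[-1,1]$, and we write $L_n$ for the quotient of $S^3\subset\C^2$ by the scalar action of $\Z_n$, which is $L(n,1)$ up to orientation.
The exterior of a knot $K\subset S^3$ is $E_K$.
Our ground field is $\F=\overline\F_2$.
Each nonzero element of $\F$ has odd order and a unique square root.

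\subsection{Bar-Natan's complex}\label{subsec:BN}

Fix a finite set $B\subset\partial D^2$.
The objects of Bar-Natan's category are the crossingless tangles in $D^2$ with boundary $B$.
The morphisms are $\F$--linear combinations of dotted cobordisms embedded in $D^2\times[0,1]$ and vertical over $B$, up to isotopy rel boundary and the following local relations~\cite[Section~11.2]{BN05}.
An undotted sphere is $0$, a once-dotted sphere is $1$, and a component with two dots is $0$.
Finally, there is \emph{neck-cutting}: a surface with a neck is the sum of the two surfaces obtained by compressing the neck and putting a dot on one of the two new disks.

We grade cobordisms by
$$\deg S=\tfrac12|B|-\chi(S)+2\#\{\text{dots}\}.$$
We allow direct sums and formal shifts $R\{j\}$ with $j\in\frac12\Z$, and we give $S\colon R\{j\}\to R'\{j'\}$ the degree $\deg S+j-j'$.
There is a degree-zero \emph{delooping} isomorphism between a circle and $\varnothing\{-1\}\oplus\varnothing\{1\}$~\cite{BN07}.

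The complex $\Kh D$ of a tangle diagram $D$ is the sum of the smoothings of $D$, with differential the sum of the saddles from $0$--smoothings to $1$--smoothings.
Each $0$--smoothed crossing contributes a shift of $-\frac12$, and each $1$--smoothed crossing a shift of $+\frac12$.
This differs from the usual complex by an overall shift, and it does not depend on an orientation.

\begin{theorem}[Bar-Natan, {\cite[Sections~4 and~8]{BN05}}]\label{thm:BN}
A movie of an orientable tangle cobordism from $D$ to $D'$ induces a chain map $\Kh D\to\Kh{D'}$ with the following properties.
\begin{enumerate}
\item It is the composition of local maps assigned to the elementary moves. Planar isotopies and Morse moves are assigned their traces.
\item Its homotopy class depends only on the isotopy class of the cobordism rel boundary.
\item The local map of a Reidemeister move is a homogeneous homotopy equivalence defined over $\F_2$. Up to homotopy, it is the only such equivalence between the two local tangles.
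\end{enumerate}
\end{theorem}

Part (2) is~\cite[Theorems~4 and~5]{BN05}, whose sign ambiguity disappears in characteristic two.
Part (3) is the statement that the local tangles are $Kh$--simple.
With our shifts, births and deaths have degree $-1$, saddles have degree $1$, and the second and third Reidemeister moves have degree $0$.
A first Reidemeister move that changes the writhe by $\pm1$ has degree $\pm\frac32$.

\subsection{Kauffman bracket skein modules}\label{subsec:KB}

Let $A\in\F$ have odd order $p$, and let $\delta=A^2+A^{-2}$.
The skein module $\Kk(M)$ of an oriented $3$--manifold $M$ is spanned over $\F$ by the isotopy classes of framed links, including the empty link $\varnothing$.
A crossing equals $A$ times its $0$--smoothing plus $A^{-1}$ times its $1$--smoothing, and a trivial circle equals $\delta$.
For a link $\ell\subset S^3$, the bracket is defined by $\ell=\langle\ell\rangle\varnothing$.
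For a knot $K$, the bracket $\langle K\rangle$ is $\delta V_K(A^{-4})$ times a power of $A$, where $V_K$ is the Jones polynomial.
The skein module of a thickened surface is free, over any ground ring, on the multicurves without trivial components~\cite{Prz99}.

Let $\Cc(M)$ be the skein module with parameter $1$ in place of $A$.
It is a commutative algebra, generated by classes $[g]$ that depend only on the conjugacy class of $g\in\pi_1(M)$, and
\begin{equation}\label{eq:trace}
[1]=0,\qquad [g][h]=[gh]+[gh^{-1}].
\end{equation}
Let $T_m$ be the polynomial with $T_m(\lambda+\lambda^{-1})=\lambda^m+\lambda^{-m}$, so that $[g^m]=T_m([g])$.
A polynomial is evaluated on a framed knot by taking parallel copies.

\begin{theorem}[Bonahon--Wong~\cite{BW16}, L\^e~\cite{Le15}]\label{thm:BW}
The space $\Kk(M)$ is a module over $\Cc(M)$, in which $[g]$ acts on a link by adding $T_p(\gamma)$, for any framed knot $\gamma$ that represents $g$ and misses the link.
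\end{theorem}

The references work over $\C$, with $A$ a primitive $p$--th root of unity $\zeta$.
Each identity in question takes place in a union of handlebodies, whose skein module over $\Z[\zeta]$ is free.
So the identities hold over $\Z[\zeta]$, and hence over $\F$.

\section{The actions}\label{sec:actions}

In this section, we describe the actions, show that they are topologically linear, and reduce their linearity to a question about a cobordism.

\subsection{Pao's circle actions}\label{subsec:Pao}

Let $a$ and $b$ be nonzero coprime integers, and let $S^1$ act on $S^4\subset\C^2\times\R$ by
$$\lambda\cdot(z,w,h)=(\lambda^az,\lambda^bw,h).$$
The orbit space is $S^3$.
The image of $\{zw=0\}$ is an unknotted circle, which the two fixed points divide into arcs with isotropy $\Z_{|a|}$ and $\Z_{|b|}$.
The image of the torus $T=\{|z|=|w|,\ h=0\}$ is a meridian $c$ of this circle.
Identify an invariant neighborhood of $T$ with $S^1\times\nu(c)$.

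\begin{definition}
For a knot $K$, let $X_K$ be obtained from $S^4$ by replacing $S^1\times\nu(c)$ with $S^1\times E_K$, where the longitude and meridian of $K$ are glued to the meridian and longitude of $c$, respectively.
\end{definition}

The circle acts on $X_K$.
The orbit space is again $S^3$, and the unknotted circle has become $K$.
We recall the proof of the following theorem, to make clear that it holds smoothly.

\begin{theorem}[Pao, \cite{Pao78}]\label{thm:Pao}
The manifold $X_K$ is diffeomorphic to $S^4$.
\end{theorem}

\begin{proof}
Let $\kappa_1$ and $\kappa_2$ be the coordinate circles of $T$.
The gluing is determined by a basis $(s,\mu)$ of $H_1(T)$, where $s=a\kappa_1+b\kappa_2$ is the orbit and $\mu$ is glued to the meridian of $K$.
We may add multiples of $s$ to $\mu$, using a map $E_K\to S^1$.
The squares of the Dehn twists along $\kappa_1$ and $\kappa_2$ extend over $S^4$~\cite{Mon83}, so we may replace $(a,b)$ with $(a\pm2b,b)$ or $(a,b\pm2a)$.
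These moves reduce one of the weights to $\pm1$, say $b$, and then we may take $\mu=\pm\kappa_1$.
Now $T=S^1\times c_0$ for an unknot $c_0$ in an embedded $S^1\times B^3$ whose circle factor is $s$.
Replacing $\nu(c_0)$ with $E_K$ turns $B^3$ into a $3$--ball again.
\end{proof}

Now suppose that $a\equiv b\pmod n$.
Then $n$ is prime to $ab$, so $\Z_n\subset S^1$ acts on $X_K$ freely away from the two fixed points, and by scalars on $\C^2$ near each of them.
Removing an invariant ball about one fixed point gives an action on $B^4$.
Blowing up that point instead, and reversing orientation, gives an action on $\CP^2$ that fixes a point and a line.
This action extends to a circle action, so it is homologically trivial.
We call these the three \emph{associated actions}.

Let $W_K$ be the quotient by $\Z_n$ of the complement in $X_K$ of the caps $\{|h|>\frac12\}$.
It is obtained from $L_n\times I$ by replacing $(S^1/\Z_n)\times\nu(c)$ with $(S^1/\Z_n)\times E_K$.
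By Theorem~\ref{thm:Pao}, its universal cover is diffeomorphic to $S^3\times I$.

\begin{lemma}\label{lem:linear_product}
If one of the associated actions is linear, then $W_K$ is diffeomorphic to $L_n\times I$.
\end{lemma}

\begin{proof}
In each case, $W_K$ is the quotient of the complement of an invariant tubular neighborhood of the fixed-point set.
Such neighborhoods are unique up to equivariant isotopy~\cite[Chapter~VI]{Bre72}.
For a semi-free linear action with the same fixed-point set, this quotient is a product.
\end{proof}

\begin{proposition}\label{prop:top}
The manifold $W_K$ is homeomorphic to $L_n\times I$ rel boundary.
Hence, the associated actions are topologically linear.
\end{proposition}

\begin{proof}
Choose a homology equivalence $g\colon E_K\to\nu(c)$ that is the gluing map on the boundary.
Extending $\mathrm{id}\times g$ by the identity gives a map $f\colon W_K\to L_n\times I$.
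It lifts to an equivariant homology equivalence of the simply connected $n$--fold covers, so it is a homotopy equivalence.
Over $\Z[\Z_n]$, its algebraic mapping cone is the tensor product of the chain complex of the circle with the acyclic $\Z$--complex $\operatorname{Cone}(g)$.
Thus $f$ is simple.

The normal invariant of $f$ lies in $H^2(L_n\times I,\partial;\Z_2)\oplus H^4(L_n\times I,\partial;\Z)$.
Since $f$ is the identity away from a neighborhood of the torus $T/\Z_n$, the first component is a multiple of the dual of this torus, which is null-homologous.
The second component measures a difference of signatures, so it vanishes too.
Finally, $L_5^s(\Z[\Z_n])=0$~\cite{HT00}.
The topological surgery sequence and $s$--cobordism theorem hold for finite groups~\cite[Chapters~7 and~11]{FQ90}, so $f$ is homotopic rel boundary to a homeomorphism.
Its lift extends over the caps by the identity.
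\end{proof}

\subsection{Stacking and twisting}\label{subsec:stack}

Let $W_K^2$ be the union of two copies of $W_K$, with the top of one glued to the bottom of the other by the identity of $L_n$.
The circle $S^1/\Z_n$ acts on $W_K^2$, and a free orbit generates $\pi_1(W_K^2)=\Z_n$.
The orbit space is $S^2\times I$, with two distinguished arcs.
Let $M$ be the exterior of these arcs.
Then $M=M_1\cup M_2$ is the union of two copies of $E_K$ along a meridional annulus, so $M\cong E_{K\#K}$.
Since $H^2(M)=0$, the preimage of $M$ in $W_K^2$ is a product $S^1\times M$.
Let $\tau\colon M\to M$ be a Dehn twist along the annulus.

\begin{lemma}\label{lem:twist}
Suppose that $W_K$ is diffeomorphic to $L_n\times I$, or that $a+b=1$.
Then, for every framed link $\ell\subset M$, the framed surfaces $S^1\times\ell$ and $S^1\times\tau(\ell)$ are isotopic in $W_K^2$.
\end{lemma}

\begin{proof}
The loop $g_\theta=\operatorname{diag}(e^{ij\theta},e^{ik\theta})$ acts on $L_n$, commutes with the circle action, and rotates the orbit sphere $jb-ka$ times.
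Choose $j$ and $k$ with $jb-ka=1$.
On a collar $L_n\times[0,2\pi]$ just above the middle lens space, set $\widetilde\tau(x,\theta)=(g_\theta x,\theta)$, smoothed at the ends.
This extends by the identity to a diffeomorphism of $W_K^2$ covering $\tau$.

If $W_K$ is a product, then the collar extends over the whole upper copy of $W_K$.
We can then slide the support of $\widetilde\tau$ upward until it misses $S^1\times\ell$.
If $a+b=1$, take $(j,k)=(1,-1)$.
The loop then lies in $SU(2)$, which is simply connected and acts on $L_n$, so $\widetilde\tau$ is isotopic to the identity.
\end{proof}

\section{An invariant of tori in a thickened lens space}\label{sec:invariant}

Throughout this section, $p$ is odd, $L=L_p$, and $\xi\colon\pi_1(L)\to\F^\times$ is a homomorphism.
A \emph{framed link of tori} is a possibly empty, disjoint union of tori embedded in the interior of $L\times I$, with a nowhere-zero normal vector field.
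We prove the following.

\begin{theorem}\label{thm:invariant}
There is an isotopy invariant $\Phi(F)\in\F$ of framed links of tori $F\subset L\times I$ with the following properties.
\begin{enumerate}
\item $\Phi(\varnothing)=1$.
\item Suppose that a torus $F'$ bounds a solid torus that is disjoint from $F$ and has core $\gamma$, and that $F'$ is framed by the normal to this solid torus. Then
$$\Phi(F\cup F')=\left(\xi(\gamma)+\xi(\gamma)^{-1}\right)\Phi(F).$$
\item Let $M$ be a connected, oriented $3$--manifold, and let $S^1\times M$ be embedded in the interior of $L\times I$, preserving orientation, with circle factor $\gamma$. Then $\ell\mapsto\Phi(S^1\times\ell)$ defines a linear functional on $\Kk(M)$, where $A=\xi(\gamma)^{-1/2}$.
\end{enumerate}
\end{theorem}

We first evaluate surfaces in the $3$--manifold $L$.
We then use Bar-Natan's chain maps to resolve a surface in $L\times I$ into a sum of surfaces in $L$.

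\subsection{Surfaces in the lens space}\label{subsec:3d}

To keep track of powers of $\xi$, we let the evaluation of a surface take its value in a line that depends on the surface.
Fix a rank-one local system on $L$ with holonomy $\xi^{1/2}$, and let $\Ll$ be its square.
For a $0$--chain $\mathbf z=\sum m_ix_i$ with coefficients in $\frac12\Z$, let $\Ll(\mathbf z)=\bigotimes\Ll_{x_i}^{m_i}$.
A $1$--chain with boundary $\mathbf z'-\mathbf z$ gives an isomorphism $\Ll(\mathbf z)\to\Ll(\mathbf z')$ by parallel transport.
Changing the chain by a cycle $\gamma$ multiplies this isomorphism by $\xi(\gamma)$.

Let $G\subset L$ be a closed, dotted surface.
Since $p$ is odd, each component of $G$ is orientable and separating.
For a generic tangent vector field $v$ on $G$, let $Z(v)$ be the $0$--chain of its zeros, counted with index.
The \emph{weight} of $(G,v)$ is the $0$--chain $2(\text{dots})-Z(v)$.
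Its total coefficient is $\deg G=2\#\{\text{dots}\}-\chi(G)$.
The zeros of a generic homotopy between two fields form a $1$--chain, which is well defined up to boundaries because the space of fields is contractible.
So the line
$$\Ll(G)=\Ll\big(2(\text{dots})-Z(v)\big)$$
is independent of $v$, up to canonical isomorphism.
An isotopy of $G$ induces an isomorphism of these lines, which we call \emph{transport}.
If two dotted surfaces of the same degree agree outside a ball, then we identify their lines, using fields that agree outside the ball and a $1$--chain inside it.

A connected surface of degree zero is a once-dotted sphere or an undotted torus.
In both cases, $\Ll(G)$ is canonically $\F$.
For the sphere, use a $1$--chain lying in $G$.
For the torus, use a \emph{standard} field, meaning a nowhere-zero field tangent to the fibers of a fibration $G\to S^1$.
Every fibration is isotopic to a linear one, so any two standard fields are homotopic through nowhere-zero fields.

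The next lemma is the only place where we need $L$ to be $L(p,1)$, rather than another lens space of odd order.

\begin{lemma}\label{lem:torus}
Let $G\subset L$ be a torus, let $\kappa\subset G$ bound a compressing disk, and let $\eta\subset G$ be a curve meeting $\kappa$ once.
Then, the element $\xi(\eta)+\xi(\eta)^{-1}$ depends only on $G$.
\end{lemma}

\begin{proof}
Compressing disks exist because $\pi_1(L)$ is finite.
Since $\xi(\kappa)=1$, the choice of $\eta$ is immaterial.
Let $(\kappa',\eta')$ be another such pair, with $\kappa'\neq\pm\kappa$ in $H_1(G)$.
The kernel of the map from $H_1(G)$ to the homology of either side has rank one, so the two disks lie on opposite sides.
A neighborhood of the union of $G$ and the disks is then a twice-punctured lens space $L'$ of order $|\kappa\cdot\kappa'|$.
Since $L$ is prime, $L'$ is $S^3$ or $L$.

If $L'=S^3$, then $\kappa$ and $\kappa'$ generate $H_1(G)$, and $\xi$ is trivial on $G$.
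If $L'=L$, then $\kappa'=u\kappa\pm p\eta$, and $u\equiv\pm1\pmod p$ by the classification of lens spaces.
Write $\eta'=i\kappa+j\eta$.
From $\kappa'\cdot\eta'=\pm1$, we get $j\equiv\pm1\pmod p$, so $\xi(\eta')=\xi(\eta)^{\pm1}$.
\end{proof}

\begin{definition}
For a connected, dotted surface $G\subset L$, define $\ev(G)\in\Ll(G)$ to be $1$ if $G$ is a once-dotted sphere, $\xi(\eta)+\xi(\eta)^{-1}$ if $G$ is an undotted torus, and $0$ otherwise.
In general, take the tensor product over the components.
\end{definition}

\begin{proposition}\label{prop:ev}
The evaluation $\ev$ is preserved by transport and satisfies Bar-Natan's local relations.
\end{proposition}

\begin{proof}
Only neck-cutting is not immediate.
Let $G_0$ be the component containing the neck.

Suppose that the neck does not separate $G_0$.
All three terms vanish unless $G_0$ is an undotted torus.
In that case, choose a standard field tangent to circles parallel to the neck.
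It extends over the compressed sphere with zeros of index one at the centers $x_\pm$ of the new disks.
With a dot at $x_+$, the weight is $x_+-x_-$.
The line of this dotted sphere is identified with $\Ll(G_0)=\F$ by a path through the neck, while its canonical trivialization uses a path in the sphere.
The two paths form a loop homotopic to a curve $\eta$ meeting the neck once.
So the two dotted spheres contribute $\xi(\eta)$ and $\xi(\eta)^{-1}$, and their sum is $\ev(G_0)$ by Lemma~\ref{lem:torus}.

Suppose that compression splits $G_0$ into $G_1$ and $G_2$, so that $\deg G_0=\deg G_1+\deg G_2+2$.
All three terms vanish unless $\deg G_0=0$.
In that case, one piece, say $G_1$, is an undotted sphere, and only the term with the new dot on $G_1$ survives.
We must show that $\ev(G_0)=\ev(G_2)$.
If these are dotted spheres, then all the chains involved lie in the union of $G_0$ and the solid neck, which is simply connected, so equality holds.
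If they are tori, consider the ball bounded by $G_1$.
If it contains $G_2$, then both tori lie in a ball, and both evaluate to $1+1=0$.
If it does not, then $G_0$ is isotopic to $G_2$ across this ball.
\end{proof}

\subsection{The twisted trace}\label{subsec:trace}

Write $L=V\cup V'$, where $V$ and $V'$ are the images of $\{|z|\geq|w|\}$ and $\{|z|\leq|w|\}$, and let $C$ be the core of $V'$.
Let $\rho$ be the rotation of $D^2$ through $2\pi/p$.
In the coordinates $x=\sqrt2\,w$ and $t=\frac p{2\pi}\arg z$, we have
$$V=(D^2\times\R)\big/\big((x,t)\sim(\rho x,t+1)\big).$$
We call the disks $D^2\times\{t\}$ \emph{pages}, and we call $D^2\times(0,1)\subset V$ \emph{the cylinder}.
For $x\in\partial D^2$, the image of $\{x\}\times\R$ bounds the \emph{meridian disk} $\{\arg w=\arg x\}$ of $V'$.
Translation in $t$ extends to a flow on $L$ that rotates each meridian disk.
Orient $L\times I$ by $\partial_t$ followed by the orientation of $D^2\times I$.
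Let $q$ be the value of $\xi$ on the core of $V$, oriented by $t$, and fix a nonzero parallel section $e$ of $\Ll$ over the cylinder.

Let $B\subset\partial D^2$ be finite and $\rho$--invariant.
It determines $|B|/p$ meridian disks; let $\mathbf z_B$ be the sum of their centers.
A dotted cobordism $S\colon R\to\rho R$ between crossingless tangles with boundary $B$ closes up in $V$, and adding the meridian disks gives a closed surface $\widehat S\subset L$.
Choose a field on $\widehat S$ that rotates each meridian disk and is positively transverse to the page $t=0$.
Its weight is $-\mathbf z_B$ plus a chain in the cylinder with total coefficient $\deg S$.
So we can define $\tr(S)\in\Ll(-\mathbf z_B)$ by
$$\ev(\widehat S)=\tr(S)\otimes e^{\deg S}.$$
By Proposition~\ref{prop:ev}, $\tr$ is a well-defined linear map on the morphisms $R\to\rho R$.

Given $S'\colon R\to R'$ and $S''\colon R'\to\rho R$, the flow carries the closure of $S''S'$ to the closure of $\rho(S')S''$.
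In doing so, it moves weight of total coefficient $\deg S'$ downward through the page $t=0$.
Transport therefore multiplies the generator $e^{\deg S''S'}$ by $q^{-\deg S'}$, and
\begin{equation}\label{eq:cyclic}
\tr(S''S')=q^{\deg S'}\tr\big(\rho(S')S''\big).
\end{equation}

For a matrix $f=(f_{ik})$ of morphisms from $\bigoplus R_i\{j_i\}$ to $\bigoplus\rho R_i\{j_i\}$, set
$$\tr(f)=\sum_iq^{j_i}\tr(f_{ii}).$$
If $f'$ is a homogeneous matrix, then an entry $R\{j\}\to R'\{j'\}$ of $f'$ consists of cobordisms of degree $\deg f'+j'-j$.
It follows that~\eqref{eq:cyclic} also holds with homogeneous matrices in place of $S'$ and $S''$.
In particular, $\tr$ is unchanged by degree-zero isomorphisms, such as delooping.
Since the differential $d$ has degree zero, we also get $\tr(hd+\rho(d)h)=2\tr(hd)=0$.
So the trace of a chain map $\Kh D\to\rho\Kh D$ depends only on its homotopy class.

\subsection{Definition and invariance}\label{subsec:invariance}

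Let $F$ be a framed link of tori.
For generic tangent and normal fields $v$ and $u$ on $F$, the \emph{weight} is the projection to $L$ of $-Z(v)+\frac32Z(u)$.
As before, it defines a line $\Ll(F)$, independent of the fields.
A standard field and the framing identify $\Ll(F)$ with $\F$, and transport along an isotopy preserves this identification.

\begin{definition}
We say that $F$ is \emph{adapted} if
\begin{enumerate}
\item over a neighborhood of $V'$, it consists of meridian disks lying in $L\times\{0\}$; and
\item over $V$, it is given by a generic movie of tangle diagrams $D_t\subset D^2$, with $D_{t+1}=\rho D_t$ and with no move occurring at $t=0$.
\end{enumerate}
\end{definition}

If $F$ is adapted, then the movie gives a chain map $f\colon\Kh{D_0}\to\rho\Kh{D_0}$.
Let $v$ rotate the meridian disks and be gradient-like for $t$ over $V$, and let $u$ be the normal component of the $I$--direction.
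Over $V$, the zeros of $v$ occur at the Morse moves.
The zeros of $u$ occur at the first Reidemeister moves, and the index of such a zero is the change in writhe; this fixes our sign convention for $Z(u)$.
Comparing with Subsection~\ref{subsec:BN}, we see that \emph{the weight of each elementary move equals the degree of its chain map}.
So we can define
$$\Phi(F)=\tr(f)\otimes e^{\deg f}\in\Ll(F)=\F.$$

\begin{proposition}\label{prop:invariance}
Every framed link of tori is isotopic to an adapted one, and isotopic adapted links have the same value of $\Phi$.
\end{proposition}

\begin{proof}
We check that $\Phi$ is preserved by transport along three kinds of isotopy, and then we show that these suffice.

\textbf{Step 1:} \emph{Isotopies supported in $V\times I$.}
First consider translation in $t$.
It replaces $f=f''f'$ with $\rho(f')f''$, and it moves weight of total coefficient $\deg f'$ downward through the page $t=0$.
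So it preserves $\Phi$, by the matrix form of~\eqref{eq:cyclic}.
Now, an isotopy supported in $V\times I$ can be broken into isotopies between adapted links, each of which is stationary over a neighborhood of some page.
After a translation, this is the page $t=0$.
The homotopy class of $f$ is then unchanged, by Theorem~\ref{thm:BN}(2), and no weight leaves the cylinder.

\textbf{Step 2:} \emph{Flat isotopies.}
Suppose that $F$ lies in $L\times\{0\}$ over an open set $U\subset L$, and that an ambient isotopy of $L$ supported in $U$ carries $F$ to another adapted link $F'$.
By Theorem~\ref{thm:BN}(1), each diagonal entry of $f$ closes up to a sum of surfaces $\widehat S$ that coincide with the projection of $F$ away from a small neighborhood of its double points.
Inside that neighborhood, they are given by local rules.
So the corresponding surfaces for $F'$ are the images of the $\widehat S$ under the isotopy, and they appear with the same shifts.

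In the definition of $\Phi$, the line $\Ll(\widehat S)$ is identified with $\Ll(F)$ by a $1$--chain in the cylinder that bounds the difference of their weights.
Choose the fields to agree where the surfaces do.
This difference is then supported near the double points, and the isotopy does not move it.
So the identification commutes with transport, and $\Phi(F')=\Phi(F)$ by Proposition~\ref{prop:ev}.

\textbf{Step 3:} \emph{Exchanges.}
Suppose that $F'$ is obtained by exchanging two adjacent meridian disks, one passing above the other in the $I$--direction.
This inserts the product of a meridian of $V'$ with a braid generator in a collar of $\partial V$.
Thus, each $D_t$ acquires $p$ crossings near $\partial D^2$, which are independent of $t$ and are permuted cyclically by $\rho$.
The new chain map is $f$ extended by the identity.
Its diagonal entries vanish unless all $p$ new crossings are smoothed in the same way.

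One of these two smoothings joins the two meridian disks by an annulus, which produces an undotted sphere and contributes zero.
The other returns the diagonal entries of $f$, with an additional shift of $\pm p/2$, and $q^{\pm p/2}=1$.
The isotopy exchanges two points of $\mathbf z_B$ within a ball and creates no other weight.
So $\Phi(F')=\Phi(F)$.

\textbf{Step 4:} \emph{General isotopies.}
Call $F$ \emph{regular} if it is transverse to the annulus $Q=C\times I$ and the points of $F\cap Q$ have distinct projections to $C$.
This holds generically.
Given a regular link, slide these points vertically to $C\times\{0\}$, straighten $F$ so that it consists of meridian disks over a thin neighborhood of $C$, expand that neighborhood radially over $V'$, and perturb over $V$.
The result is adapted, and it is well defined up to the isotopies of Step~1.

Along a path of regular links, the result changes by the isotopies of Step~1 and by motions of the meridian disks along $C$, which are flat isotopies.
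A generic isotopy fails to be regular at finitely many moments, of two kinds.
At the first kind, two points of $F\cap Q$ have the same projection to $C$, and the adapted link changes by an exchange.
At the second kind, a pair of intersection points is born or dies at a tangency.
Let $(x_1,x_2)$ be local coordinates normal to $Q$, and let $y_1$ and $y_2$ be coordinates on $C$ and $I$.
After an isotopy preserving $Q$, the family is given near the tangency by the standard model
$$y_2=0,\qquad x_2=y_1^2-r,$$
where $r$ is the parameter.
The other points of $F\cap Q$ project to other points of $C$, so no other part of $F$ lies over a small ball about the projection of the tangency.
Hence, the adapted link changes by a flat isotopy.
\end{proof}

\subsection{The skein relations}\label{subsec:relations}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
Proposition~\ref{prop:invariance} defines $\Phi$, and (1) is clear.
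For (2) and (3), consider an orientation-preserving embedding of $S^1\times B^3$, with core $\gamma$, and a link $F_*$ that meets it in $S^1\times\sigma$, with the blackboard framing.
Here, the diagram $\sigma$ is either a circle or a single crossing.
If $\sigma$ is a circle, let $F_0=F_1$ be the result of deleting it, and put $k=1$.
If $\sigma$ is a crossing, as in (3), let $F_0$ and $F_1$ be the results of smoothing it, and put $k=\frac12$.
It suffices to prove that
\begin{equation}\label{eq:skein}
\Phi(F_*)=\xi(\gamma)^{-k}\Phi(F_0)+\xi(\gamma)^k\Phi(F_1).
\end{equation}

Homotopic circles in a $4$--manifold are isotopic, so we may assume that $\gamma$ lies in $V\times\{0\}$ and meets each page positively and transversely, in $m\geq1$ points.
Then $\xi(\gamma)=q^m$.
Since $\pi_1(SO(2))\to\pi_1(SO(3))$ is onto, we may also assume that each $B^3$ is a tiny ball in the product of a page with $I$, and that its vertical direction is the $I$--direction.
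Make the rest of the link adapted and in general position.
The movies of $F_*$, $F_0$, and $F_1$ then agree outside $m$ small moving disks, each of which contains a copy of $\sigma$ in the case of $F_*$.
The only moves involving these disks are planar isotopies and finitely many \emph{passes}, in which another strand slides over or under one of them.

After delooping, $\Kh\sigma$ is the sum of two crossingless tangles, with shifts $-k$ and $k$; label them $0$ and $1$.
So the complex of each frame of $F_*$ is a sum of blocks indexed by $\epsilon\in\{0,1\}^m$.
We claim that, up to homotopy, the map of each move never decreases a coordinate of $\epsilon$, and that its part preserving $\epsilon$ is the map of the same move on the resolved diagram.
This is clear except for passes, which we consider locally.

Suppose that $\sigma$ is a circle.
A pass gives a degree-zero automorphism of $R\{-1\}\oplus R\{1\}$ defined over $\F_2$, where $R$ is an arc.
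The endomorphisms of $R$ are spanned by the identity and the dot, which have degrees $0$ and $2$.
So the automorphism is triangular in the required direction, with identities on the diagonal.

Suppose that $\sigma$ is a crossing.
The local complexes before and after the pass are the cones of saddle maps $d_\sigma$ and $d_\sigma'$.
Let $g_0$ and $g_1$ be the maps of the pass for the two smoothings.
By Theorem~\ref{thm:BN}(2), the maps $d_\sigma'g_0$ and $g_1d_\sigma$ are homotopic over $\F_2$.
A homotopy gives a triangular map of cones with diagonal $(g_0,g_1)$.
This is a degree-zero homotopy equivalence, so by Theorem~\ref{thm:BN}(3) it is homotopic to the map of the third Reidemeister move.
This proves the claim.

Since $\gamma$ is connected, the movie followed by $\rho^{-1}$ permutes the $m$ disks cyclically.
So the block $\epsilon$ can contribute to the trace only if $\epsilon$ is coordinatewise at least its own cyclic shift, which forces $\epsilon$ to be constant.
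The two constant blocks have shifts $\mp mk$, so
$$\tr(f_*)=q^{-mk}\tr(f_0)+q^{mk}\tr(f_1).$$

It remains to compare the trivializations of the three lines.
The framings agree outside $S^1\times B^3$ and are vertical inside it.
We can choose standard fields that agree outside $S^1\times B^3$ and are tangent to $S^1$ inside it; in (3), use the circle factor of $S^1\times M$.
These fields are positively transverse to the pages inside $S^1\times B^3$.
So the homotopies to the fields $v$ and $u$ used in defining $\Phi$ can be chosen to agree outside $S^1\times B^3$ and to have no zeros inside it.
The three trivializations therefore agree, and~\eqref{eq:skein} follows.
\end{proof}

\section{Skein modules of two-bridge knots}\label{sec:skein}

In this section, $A\in\F$ has odd order $p\geq5$, so that $\delta\neq0,1$.
For a knot exterior $M$, let $x$ be the operator on $\Kk(M)$ that adds a meridian near $\partial M$, and let
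$$\Nn(M)=\Kk(M)\big/(x-A^4-A^{-4})\Kk(M).$$
If $\mu$ is a meridian, then $[\mu]$ acts on $\Nn(M)$ as $T_p(A^4+A^{-4})=0$.
By~\eqref{eq:trace}, $[g\mu]$ and $[g\mu^{-1}]$ act in the same way.
So \emph{the action of $[g]$ on $\Nn(M)$ depends only on $g$ modulo the squares of meridians}.

\subsection{Dividing the empty link}\label{subsec:divide}

\begin{proposition}\label{prop:divide}
Let $K$ be a two-bridge knot with $\langle K\rangle=0$.
Then, there are meridians $\mu,\mu'\in\pi_1(E_K)$ and an element $\zeta\in\Nn(E_K)$ such that $\varnothing=[\mu\mu']\zeta$.
\end{proposition}

We begin with some notation.
Let $H\subset E_K$ be the exterior of the two arcs in one of the bridge balls, and let $\Sigma\subset\partial H$ be the four-holed bridge sphere.
Since $H$ is a thickened pair of pants, $\Kk(H)=\F[x_1,x_2,y]$, where the $x_i$ are meridians and $y$ encircles both arcs.
In $\pi_1(H)$, the curve $y$ is a product $\mu\mu'$ of two meridians.
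Setting $x_1=x_2=A^4+A^{-4}$ gives a quotient $P=\F[y]$, which maps to $\Nn(E_K)$.
The class $[\mu\mu']$ acts on $P$ as multiplication by $Y=T_p(y)$, and $P$ is free of rank $p$ over $\F[Y]$.

Curves on $\Sigma$ act on $P$, and they act $\F[Y]$--linearly by Theorem~\ref{thm:BW}.
Index the essential, non-peripheral curves $c_{(\alpha,\beta)}$ by primitive vectors up to sign, so that $c_{(1,0)}=y$ and $c_{(0,1)}$ bounds the disk $\Delta\subset H$ separating the arcs.
Let $c'$ be the curve that bounds the corresponding disk in the other bridge ball.
After half-twists along $\Delta$, we may assume that $c'=c_{(\alpha,\beta)}$ with $0\leq\beta\leq\alpha$.
Since $K$ is a knot, $\alpha$ is odd.

\begin{lemma}\label{lem:charpoly}
The characteristic polynomial of $c'$ acting on $P$, over $\F[Y]$, is $T_p(t)-T_\alpha(Y)$.
\end{lemma}

\begin{proof}
The quotient of $\pi_1(H)$ by the squares of meridians is infinite dihedral.
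In it, $c'$ is conjugate to $(\mu\mu')^{\pm\alpha}$, because a lift of $c'$ winds $\alpha$ times around the solid torus that is the double branched cover of the ball.
So $T_p(c')=[c']=T_\alpha(Y)$ as operators on $P$.
It remains to show that $c'$ satisfies no nonzero polynomial of degree less than $p$ over $\F[Y]$.

We claim that, for every primitive $(\alpha,\beta)$ with $0\leq\beta\leq\alpha$, there is a constant $r\neq0$ with
\begin{equation}\label{eq:leading}
c_{(\alpha,\beta)}y^j=rA^{-4\beta j}y^{j+\alpha}+(\text{lower terms})\qquad\text{for all }j\geq0.
\end{equation}
A circle around $m$ parallel strands equals $A^{2m+2}+A^{-2m-2}$ times those strands, plus terms with turnbacks~\cite[Chapter~14]{Lic97}.
The link $y^j$ meets $\Delta$ in $2j$ points, and a link meeting $\Delta$ in fewer points has degree less than $j$ in $y$.
Hence,
$$c_{(0,1)}y^j=(A^{4j+2}+A^{-4j-2})y^j+(\text{lower terms}).$$
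With a suitable choice of sign for the second coordinate, resolving two crossings gives
$$c_uc_v=A^{\pm2}c_{u+v}+A^{\mp2}c_{u-v}+(\text{scalar})\qquad\text{when }\det(u,v)=\pm1;$$
see~\cite{BP00}.
Thus, up to adding a scalar, $(A^4+A^{-4})c_{(1,1)}=A^2yc_{(0,1)}+A^{-2}c_{(0,1)}y$.
So $c_{(1,1)}y^j$ has leading term $A^{-4j-4}y^{j+1}$, which proves~\eqref{eq:leading} for $\alpha=1$.
If $\alpha\geq2$, write $(\alpha,\beta)=u+v$ as the sum of its Farey parents.
By induction, $c_{u-v}$ raises degree by less than $\alpha$.
So $c_{u+v}$ and $A^{\mp2}c_uc_v$ have the same leading terms, and~\eqref{eq:leading} follows.

Now suppose that $\sum_{i=0}^{p-1}g_i(Y)(c')^i=0$, with the $g_i$ not all zero.
Consider the indices $i$ for which $p\deg g_i+i\alpha$ is largest.
Applying the relation to $y^j$ and taking the leading coefficient gives $\sum r_iA^{-4\beta ij}=0$ for all $j$, where the sum is over these indices and each $r_i$ is a nonzero constant.
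For these indices, the numbers $i\alpha$ are all congruent modulo $p$.
Since $\gcd(\alpha,\beta)=1$, the numbers $i\beta$ are distinct modulo $p$.
This contradicts the linear independence of characters.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:divide}]
Since $T_p(\delta)=0$, Lemma~\ref{lem:charpoly} gives $\det(c'-\delta)=T_\alpha(Y)$.
As $\alpha$ is odd, this polynomial has a simple zero at $Y=0$.
Therefore, the space
$$\overline P=P\big/\big((c'-\delta)P+YP\big)$$
is one-dimensional.

For a link $\ell\subset E_K$, let $J(\ell)=\langle\ell\cup K\rangle$.
A meridian around one strand multiplies the bracket by $A^4+A^{-4}$, so $J$ is defined on $\Nn(E_K)$, and hence on $P$.
The subspace $(c'-\delta)P$ maps to zero in $\Nn(E_K)$, because $c'$ bounds a disk outside $H$.
The functional $J$ also vanishes on $YP$, by Theorem~\ref{thm:BW} applied to $S^3$, where $[y]=[1]=0$.
So $J$ descends to $\overline P$.

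We claim that $J\neq0$ on $P$.
The skein space of a ball with four boundary points has a basis of two crossingless tangles.
The gluing pairing has matrix $\left(\begin{smallmatrix}\delta^2&\delta\\ \delta&\delta^2\end{smallmatrix}\right)$, which is invertible since $\delta\neq0,1$.
The tangle in the second bridge ball is nonzero in this space, as it is obtained from a crossingless tangle by a braid.
Encircling the two arcs of the first ball by $y$ gives $A^6+A^{-6}$ times those arcs, plus $\delta^2$ times the other crossingless tangle.
So the arcs with and without $y$ form a basis, and $J(1)$ and $J(y)$ are not both zero.

Thus $J$ is injective on $\overline P$.
Since $J(1)=\langle K\rangle=0$, we conclude that $1\in(c'-\delta)P+YP$.
Mapping to $\Nn(E_K)$ gives the result.
\end{proof}

Recall from Subsection~\ref{subsec:stack} the exterior $M=M_1\cup M_2$ of $K\#K$ and its twist $\tau$.

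\begin{corollary}\label{cor:vanish}
Let $K$ be a two-bridge knot with $\langle K\rangle=0$.
Then, every $\tau$--invariant linear functional on $\Nn(M)$ vanishes on the empty link.
\end{corollary}

\begin{proof}
Let $\mu$ be the core of the annulus $M_1\cap M_2$.
All meridians of a knot are conjugate up to inversion.
So Proposition~\ref{prop:divide} gives meridians $\mu_i\in\pi_1(M_i)$ and elements $\zeta_i\in\Nn(M_i)$ with $\varnothing=[\mu_i\mu]\zeta_i$.
Let $\zeta\in\Nn(M)$ be the disjoint union of $\zeta_1$ and $\zeta_2$, which is fixed by $\tau$.
The twist fixes $\pi_1(M_1)$ and conjugates $\pi_1(M_2)$ by $\mu^{\pm1}$.
Using~\eqref{eq:trace} and working modulo the squares of meridians, we find that
$$\varnothing=[\mu_1\mu][\mu_2\mu]\zeta=[\mu_1\mu\mu_2\mu^{-1}]\zeta+[\mu_1\mu_2]\zeta=\tau\big([\mu_1\mu_2]\zeta\big)-[\mu_1\mu_2]\zeta.$$
An invariant functional vanishes on the right-hand side.
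\end{proof}

\subsection{Knots with vanishing bracket}\label{subsec:knots}

\begin{proposition}\label{prop:knots}
For every $A\in\F$ of odd order $p\geq5$, there is a two-bridge knot $K$ with $\langle K\rangle=0$.
\end{proposition}

\begin{proof}
Consider again the skein space of a ball with four boundary points, with its nondegenerate pairing.
The three-strand braid group acts on it by twisting three of the points.
For $i=1,2$, let $v_i$ be the crossingless tangle that joins the points $i$ and $i+1$.
The generator $\sigma_i$ acts by $A^{-3}$ on the line $\F v_i$ and by $A$ on the line $v_i^\perp$.
These four lines are distinct, by the form of the pairing.
The bracket of the plat closure of a braid $g$ is the pairing of $v_1$ with $gv_1$, so we seek a braid taking $\F v_1$ to $v_1^\perp$.

The image $\Gamma$ of the braid group in $PGL_2(\F)\cong SL_2(\F)$ is finite and fixes no line.
By Dickson's classification~\cite{Dic01}, such a group is either dihedral of twice odd order or conjugate to $SL_2(\F_{2^r})$ for some $r$.
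Since $\Gamma$ is generated by elements of odd order $p$, it is not dihedral.
Every element of $SL_2(\F_{2^r})$ is conjugate in that group to its inverse, and an element that conjugates $\sigma_1$ to $\sigma_1^{-1}$ exchanges its two eigenlines.
This gives the required braid $g$.

Finally, $\sigma_1^p$ and $\sigma_2^p$ are trivial in $\Gamma$, but their permutations generate the symmetric group on three letters.
Multiplying $g$ by a suitable word in them makes its plat closure connected.
\end{proof}

\section{Nonlinearity}\label{sec:proofs}

In this section, we combine the preceding results and give examples.

\subsection{Proofs of the main theorems}

\begin{proposition}\label{prop:no_embedding}
Let $K$ be a two-bridge knot such that $V_K$ has a root of order $p\geq5$ in $\F$.
Let $n=p$, and suppose that $a\equiv b$ and $2a\equiv1\pmod p$.
Suppose that $W_K$ is diffeomorphic to $L_p\times I$, or that $a+b=1$.
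Then, no embedding of $W_K^2$ in $L_p\times I$ induces an isomorphism of fundamental groups.
\end{proposition}

\begin{proof}
Suppose that there is such an embedding.
We may push it into the interior, and after reflecting $I$ if necessary, we may assume that it preserves the orientation of $S^1\times M$.
Choose $A$ so that $A^{-4}$ is the given root.
Then $A$ has order $p$, and $\langle K\rangle=0$.
The free orbit $s$ generates $\pi_1(L_p)$, so we can define $\xi$ by $\xi(s)=A^{-2}$.
By Theorem~\ref{thm:invariant}, the formula $\varphi(\ell)=\Phi(S^1\times\ell)$ defines a linear functional on $\Kk(M)$ with $\varphi(\varnothing)=1$.

A meridian near $\partial M$ bounds a disk in the orbit space that misses $\ell$ and meets the arc with isotropy $\Z_{|a|}$ once.
The preimage of this disk is a solid torus, whose core $\gamma$ satisfies $\gamma^a=s$ in $\pi_1(L_p)$ when suitably oriented.
Since $2a\equiv1\pmod p$, we have $\xi(\gamma)=\xi(s)^2=A^{-4}$.
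Theorem~\ref{thm:invariant}(2) now gives $\varphi(x\ell)=(A^4+A^{-4})\varphi(\ell)$, so $\varphi$ descends to $\Nn(M)$.

By Lemma~\ref{lem:twist}, $\varphi$ is $\tau$--invariant.
So $\varphi(\varnothing)=0$ by Corollary~\ref{cor:vanish}, a contradiction.
\end{proof}

\begin{theorem}\label{thm:jones}
Let $K$ be a two-bridge knot whose Jones polynomial has a root of multiplicative order $p\geq5$ in $\overline\F_2$.
Let $n$ be a multiple of $p$, and let $a$ and $b$ be coprime integers with $a\equiv b\pmod n$ and $2a\equiv1\pmod p$.
Then, the quotient $W_K$ of the exterior of the fixed points of Pao's action by $\Z_n$ is not diffeomorphic to $L(n,1)\times I$.
\end{theorem}

\begin{proof}
The quotient by $\Z_p$ covers the quotient by $\Z_n$, so it suffices to treat $n=p$.
If $W_K$ were diffeomorphic to $L_p\times I$, then so would be $W_K^2$, contradicting Proposition~\ref{prop:no_embedding}.
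\end{proof}

\begin{theorem}\label{thm:main}
Let $n$ be a positive integer with an odd divisor greater than three.
There are smooth, orientation-preserving, semi-free $\Z_n$--actions
\begin{enumerate}
\item on the standard $S^4$, with two fixed points;
\item on the standard $B^4$, with one fixed point; and
\item on the standard $\CP^2$, homologically trivial and fixing a point and a projective line,
\end{enumerate}
each of which is topologically equivalent to a linear action, but is not smoothly equivalent to any linear action.
\end{theorem}

\begin{proof}
Let $p\geq5$ be an odd divisor of $n$.
By Proposition~\ref{prop:knots}, there is a two-bridge knot $K$ such that $V_K$ has a root of order $p$ in $\F$.
Since $\Z_n^\times\to\Z_p^\times$ is onto, we can choose $a>0$ prime to $n$ with $2a\equiv1\pmod p$.
Let $b=a+n$.
The associated actions are on the standard manifolds by Theorem~\ref{thm:Pao}, and they are topologically linear by Proposition~\ref{prop:top}.
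They are not linear, by Lemma~\ref{lem:linear_product} and Theorem~\ref{thm:jones}.
\end{proof}

\begin{corollary}\label{cor:closed}
Let $p\geq5$ be odd.
\begin{enumerate}
\item There is a smooth $4$--manifold that is homeomorphic but not diffeomorphic to $S^1\times L(p,1)$ and is $p$--fold covered by the standard $S^1\times S^3$.
\item There is a smooth, semi-free $\Z_p$--action on the standard $\R^4$ with one fixed point that is topologically linear but not linear.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $n=p$ and $(a,b)=\left(\frac{1+p}2,\frac{1-p}2\right)$, so that $a+b=1$, and choose $K$ by Proposition~\ref{prop:knots}.

For (1), glue the two ends of $W_K$ together.
The result is homeomorphic to $S^1\times L_p$, by Proposition~\ref{prop:top}.
It is $p$--fold covered by the mapping torus of an orientation-preserving diffeomorphism of $S^3$, which is $S^1\times S^3$ by Cerf's theorem.
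Its infinite cyclic cover contains $W_K^2$ and has the same fundamental group, so by Proposition~\ref{prop:no_embedding} this cover is not diffeomorphic to $\R\times L_p$.

For (2), delete the upper fixed point from $X_K$.
If the resulting action were linear, then the union $W$ of $W_K$ with an open collar along its top would be diffeomorphic to $L_p\times[0,\infty)$.
We could take this diffeomorphism to be the identity on the boundary.
The open collar would then contain a second copy of $W_K$, stacked on the first.
So $W_K^2$ would embed in $W\cong L_p\times[0,\infty)$, again contradicting Proposition~\ref{prop:no_embedding}.
\end{proof}

\subsection{Examples}

\begin{example}
The figure-eight knot has Jones polynomial $t^{-2}-t^{-1}+1-t+t^2$, whose roots in $\F$ have order five.
So the subgroup $\Z_5$ of Pao's action for this knot, with weights $(3,-2)$, is nonlinear.
The trefoil has Jones polynomial $t(1+t^2-t^3)$, whose nonzero roots in $\F$ have order seven.
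With weights $(4,-3)$, it gives a nonlinear $\Z_7$--action.
\end{example}

\begin{example}
Every nontrivial two-bridge knot $K$ gives an example for some $p$.
Since $K$ is alternating, $V_K$ has positive span and extreme coefficients $\pm1$~\cite[Chapter~5]{Lic97}, so it has a nonzero root in $\F$.
The order of this root is neither one nor three, because $V_K(1)=V_K(e^{2\pi i/3})=1$.
\end{example}

\section{Open questions and further directions}\label{sec:open}

Our argument needs the values of $\xi$ on a free orbit and on an exceptional orbit to be neither equal nor inverse.
This is impossible for groups of order two or three.

\begin{question}
Is every smooth action of $\Z_2$ or $\Z_3$ on $S^4$ with two fixed points linear?
\end{question}

We distinguish our actions from the linear ones, but not from one another.
Doing so seems to require a version of $\Phi$ in characteristic zero that is defined on the manifolds $W_K$ themselves.

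\begin{question}
For a fixed prime $p\geq5$, do Pao's circle actions contain infinitely many smoothly inequivalent $\Z_p$--actions with two fixed points?
\end{question}

Lemma~\ref{lem:torus} fails for the Heegaard torus of $L(p,r)$ when $r\not\equiv\pm1\pmod p$ and $\xi$ is faithful.
So, for $p$ prime, our method does not reach the other rotation numbers at an isolated fixed point.

Finally, the Unknot Linearization Conjecture concerns actions whose fixed-point set is an unknotted sphere.
A counterexample would give an exotic $S^1\times B^3$ with a standard finite cover.
Theorem~\ref{thm:invariant} applies to $S^1\times B^3\subset L_p\times I$, so it supplies an obstruction in that setting too.
What is missing is a construction with infinite cyclic fundamental group that violates it.

\end{document}
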